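\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{EG}[Thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\G}{{\bf G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fQ}{{\mathfrak Q}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\fT}{{\mathfrak T}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fc}{{\mathfrak c}}
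\newcommand{\Bun}{\mathfrak{B}un_{\G}}
\newcommand{\Ob}{{\mathcal{O}b}}
\newcommand{\Sec}{{\mathrm{Sec}}}
\newcommand{\Spec}{{\mathrm{Spec}}}
\newcommand{\Pic}{{\mathrm{Pic}}}
\newcommand{\Gr}{{\mathrm{Gr}}}
\newcommand{\vir}{{\mathrm{vir}}}
\newcommand{\ext}{{\mathrm{ext}}}
\newcommand{\cl}{{\mathrm{cl}}}
\newcommand{\WmodG}{W/\!\!/\G}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title[Virtual classes for stable quasimaps]{Virtual classes for stable quasimaps without the complete intersection hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct virtual classes on the moduli stacks of stable quasimaps to a nonsingular GIT quotient of an affine variety with arbitrary singularities in its unstable locus. They extend the known classes for local complete intersections, and they satisfy the splitting axiom and the wall-crossing formula in all genera. They are deformation invariant for terminal singularities. For canonical singularities, no extension of the known classes is deformation invariant.
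\end{abstract}

\maketitle

\section{Introduction}

This paper extends the enumerative theory of stable quasimaps to quotients of affine varieties with arbitrary singularities.

Let a reductive group $\G$ act on an affine variety $W$. Assume that the GIT quotient $X=\WmodG$ is the quotient of a nonsingular stable locus by a free action. Generalizing \cite{MOP} and \cite{CK1}, Ciocan-Fontanine, Kim, and Maulik \cite{CKM} constructed Deligne--Mumford stacks of $\epsilon$-stable quasimaps to $X$, proper over the affine quotient. This part of their theorem holds for every $W$. The singularities of $W$ enter through the obstruction theory
\begin{equation}\label{obs}
\left(R^\bullet\pi_*u^*\TT_W\right)^\vee,
\end{equation}
which is perfect if $W$ is a local complete intersection (lci). It is not perfect at any quasimap passing through a non-lci point.

For the cone over a nonsingular $X\subset\PP^N$, this confines the theory to complete intersections. Marian, Oprea, and Pandharipande \cite[\S 10.1]{MOP} had asked what happens for other $X$, and in \cite{CKM} the failure of perfectness is taken as a negative answer. One can push forward the virtual class of stable maps in this example. But the result differs from the quasimap class already for the quintic threefold, and for general $\G$ there is no morphism to push along.

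The theory has since been extended to orbifolds \cite{CCK} and to more general quotient stacks \cite{DI}. The wall-crossing formula relating it to Gromov--Witten theory was conjectured by Ciocan-Fontanine and Kim, proved by them for projective complete intersections \cite{CK3}, and proved for all lci $W$ by Zhou \cite{Zhou}. In all of these works the virtual class comes from the perfectness of \eqref{obs}.

We show that perfectness is not needed. The main results are the following.
\begin{itemize}
\item For every $W$, the stacks of quasimaps carry canonical virtual classes. They agree with the usual ones wherever \eqref{obs} is perfect, and they satisfy the splitting axiom (Theorem \ref{main}).
\item If $X$ is projective, the wall-crossing formula holds in all genera, with no condition on the singularities of $W$ (Theorem \ref{wall}).
\item The classes are deformation invariant in $\QQ$-Gorenstein families with terminal singularities (Theorem \ref{terminal}).
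\item One would like deformation invariance for all $W$. This is impossible for {\it any} extension of the classes of \cite{CKM}, already for a Gorenstein threefold with an isolated canonical singularity (Theorem \ref{nogo}).
\end{itemize}

The construction separates the obstructions of global origin from those concentrated at base points. Only the latter fail to be perfect. After auxiliary choices, we map the stack of quasimaps to a {\it local model} which remembers only the singularities at the base points. This map has a perfect relative obstruction theory. On the local model we close up the intrinsic normal cone of the lci locus, and we pull back the resulting class. Closures do not usually commute with Gysin maps, but here they do, because the local model is formally a product over the moduli of curves. This gives the splitting axiom.

The local models are built from Drinfeld's Newton groupoids \cite{Dr}, introduced for lci varieties to explain the formal arc theorem of Grinberg and Kazhdan \cite{GK}. The passage from $W$ to a complete intersection containing it is also taken from \cite{Dr}. These models play the role that maps to Artin fans play in logarithmic Gromov--Witten theory \cite{AW}. Our way of intersecting a cycle in a coherent sheaf with the zero section is that of Chang and Li \cite{CL}; see \cite{CMMP} for a related use of Nash modifications. The auxiliary choices are removed by the approximation device of Totaro and Edidin--Graham \cite{EG}.

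The paper is organized as follows. Section 2 fixes notation and recalls what we use about quasimaps and virtual pull-backs. Section 3 constructs the local models and their classes. Section 4 states and proves the main theorem.

Section 5 defines the invariants and the $I$-function, and proves the wall-crossing formula. The master space localization of \cite{Zhou} uses a perfect obstruction theory, so we give a different argument. It deduces the formula from the splitting axiom alone, working on the stack of semistable quasimaps to $\PP^N$ that appears in \cite{Zhou} and is studied by Stephens \cite{St}.

Section 6 contains the two results on deformation invariance. The counterexample uses the two smoothings of the cone over the sextic del Pezzo surface, see \cite{Al}.

\section{Preliminaries}

We work over $\CC$. Varieties are reduced and irreducible.

\subsection{Quasimaps}\label{setup}
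Let $W$ be an affine variety of dimension $n$ with an action of a reductive group $\G$, and let $\theta$ be a character of $\G$. As in \cite{CKM}, we assume:

$(i)$ $\emptyset\neq W^s=W^{ss}$;

$(ii)$ $W^s$ is nonsingular;

$(iii)$ $\G$ acts freely on $W^s$.

Put $X=W^s/\G$. After replacing $\theta$ by a multiple, we assume that $\oplus_m\Gamma(W,L_{m\theta})^\G$ is generated in degree one over the invariants.

A {\it prestable quasimap} consists of a prestable pointed curve $(C,p_1,\dots,p_k)$, a principal $\G$-bundle $P$, and a section $u$ of $P\times_\G W$ which sends the generic points, nodes, and markings to $W^s$. It has a class $\beta\in\mathrm{Hom}(\Pic^\G(W),\ZZ)$. The line bundle $\cL=P\times_\G\CC_\theta$ has nonnegative degree on each component, and its total degree is denoted $d(\beta)$. The {\it length} of a base point is the order of common vanishing of the sections of $\cL$ induced by $\Gamma(W,L_\theta)^\G$. The quasimap is {\it $\epsilon$-stable} if $\omega_C(\sum p_i)\otimes\cL^\epsilon$ is ample and all lengths are at most $1/\epsilon$.

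\begin{Thm}[{\cite[Theorems 4.1.2 and 7.1.6]{CKM}}]\label{CKMthm}
The stack $Q^\epsilon_{g,k,\beta}$ of $\epsilon$-stable quasimaps is Deligne--Mumford, of finite type, and proper over $\Spec\,\CC[W]^\G$. It has a canonical obstruction theory relative to the smooth stack $\Bun$ of curves with a principal bundle. This obstruction theory is perfect if $W$ is lci.
\end{Thm}

Let $\fQ_{g,k,\beta}$ be the stack of prestable quasimaps for which $\omega_C(\sum p_i)\otimes\cL^3$ is ample. It contains every $Q^\epsilon_{g,k,\beta}$ as an open substack. Ampleness bounds the number of components, so $\fQ_{g,k,\beta}$ is of finite type by \cite[Theorem 3.2.4 and Remark 4.2.1]{CKM}. It is a quotient stack, since its universal curve is polarized.

\subsection{Stacks of sections}
We use Kresch's Chow groups \cite{Kr} with rational coefficients, for stacks of finite type with affine stabilizers. Classes need not be homogeneous. Derived stacks are locally almost of finite presentation. Cycles and coherent sheaves on a derived stack $Z$ are those of its truncation $Z^\cl$.

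A representable morphism $f:Z'\to Z$ is {\it quasi-smooth} if $\LL_f$ has tor-amplitude in $[-1,0]$. It then induces a perfect relative obstruction theory on truncations \cite{STV}, hence a virtual pull-back $f^!$ \cite{Man}. Virtual pull-backs are functorial, and they commute with proper push-forwards and Gysin maps. They agree with the usual pull-backs for smooth morphisms and for derived base changes of lci morphisms. Neither $Z$ nor $Z'$ has to be quasi-smooth for this.

Let $\cC\to S$ be a family of projective nodal curves over a smooth stack. Let $\cY\to\cC$ be a flat morphism of finite type with affine diagonal. The sections of $\cY$ over the fibers $C$ form a derived Artin stack $\Sec(\cY)\to S$, see \cite{HR,HLP}. Its relative tangent complex at a section $y$ is
$$R\Gamma(C,y^*\TT_{\cY/\cC}),$$
where $y^*\TT$ means the dual of $Ly^*\LL$. For $\cY=\cW:=P\times_\G W$ this gives the obstruction theory of Theorem \ref{CKMthm}.

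\begin{Lemma}\label{smoothsec}
Let $\cY'\to\cY$ be smooth. The relative tangent complex of $\Sec(\cY')\to\Sec(\cY)$ at a section $y'$ has no cohomology in degrees $>1$. If $\cY'\to\cY$ is an open immersion near the images of the generic points of $C$, then $\Sec(\cY')\to\Sec(\cY)$ is smooth at $y'$.
\end{Lemma}
\begin{proof}
The cohomology sheaves of $y'^*\TT_{\cY'/\cY}$ lie in degrees $\le0$. In the second case they have finite support.
\end{proof}

Suppose that we are given a smooth surjection $\cW\to\cY$ over $\cC$. We call a point of $\cY$ {\it nonsingular}, or {\it lci}, if it is so in its fiber over $\cC$. This can be tested on $W$.

\begin{Lemma}\label{lci}
Let $y$ send the generic points and nodes of $C$ to nonsingular points of $\cY$. The following are equivalent:
\begin{enumerate}
\item $y$ takes values in the lci locus;
\item $\Sec(\cY)$ is quasi-smooth near $y$;
\item $H^2(C,y^*\TT_{\cY/\cC})=0$.
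\end{enumerate}
\end{Lemma}
\begin{proof}
The sheaves $\mathcal H^i(y^*\TT_{\cY/\cC})$ have finite support for $i\geq1$. Hence $H^i=H^0(\mathcal H^i)$ for $i\geq2$, and $(1)\Rightarrow(2)\Rightarrow(3)$.

Assume (3). Lift the formal germ of $y$ at a smooth point of $C$ to an arc $\gamma:\Spec\,\CC[[t]]\to W$. Embed $W$ in an affine space $V$, with ideal $I$. The module
$$T=H^{-1}(L\gamma^*\LL_W)=\ker\left(\gamma^*(I/I^2)\to\gamma^*\Omega_V\right)$$
is torsion, and $\mathrm{Ext}^1(T,\CC[[t]])$ is a summand of the stalk of $\mathcal H^2$. So $T=0$, and $\gamma^*(I/I^2)$ is free of rank $\mathrm{codim}_V W$. By Nakayama's lemma, $W$ is lci at $\gamma(0)$.
\end{proof}

\section{Local models}

\subsection{The extended class of a derived stack}\label{extended}
Let $Z$ be a quasi-compact derived stack, representable over a smooth stack. Put $\Ob_Z=\mathcal Ext^1(\LL_Z|_{Z^\cl},\cO_{Z^\cl})$. Let
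$$p:\Gr_Z\lra Z^\cl$$
be the Grassmannian of locally free quotients of $\Ob_Z$, of all ranks, and let $\cU_Z$ be the total space of its universal quotient. We define a cycle on $\cU_Z$.

A small smooth chart of $Z$ is presented by a nonsingular affine variety $M$ and a semi-free dg algebra over $\cO_M$, with finitely many generators in each negative degree. The truncation is a closed subscheme of $M$, and the tangent complex has the form
$$T_M\lra E_1\lra E_2\lra\cdots.$$
Let $U$ be the open set where the fibers of this complex have $H^2=0$. Over $U$, the kernel $K$ of $E_1\to E_2$ is a subbundle and $\Ob_Z=\mathrm{coker}(T_M\to K)$. The normal cone of $U$ in $M$ is a $T_M$-invariant subcone of $K$.

Write the cycle of this cone as $\sum m_i[C_i]$. Let $\eta_i$ be the generic point of the image of $C_i$ in $U$. The fiber of $C_i$ over $\eta_i$ is the preimage of an integral cone in $\Ob_Z|_{\eta_i}$. The identity quotient of $\Ob_Z|_{\eta_i}$ lifts $\eta_i$ to $\Gr_Z$ and places this cone in a fiber of $\cU_Z$. Let $\fc_i$ be its closure in $\cU_Z$, taken over the whole chart, and put $\fc_Z=\sum m_i[\fc_i]$.

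This cycle is determined by the intrinsic normal cone of $U$ and its embedding in $h^1/h^0$ of the tangent complex. By \cite{BF}, it is independent of the presentation and compatible with smooth morphisms of charts. It therefore descends to $\cU_Z$.

\begin{Def}
The {\rm extended class} of $Z$ is $[Z]^\ext=p_*0^!\fc_Z\in A_*(Z)$, where $0$ is the zero section of $\cU_Z$.
\end{Def}

\begin{Lemma}\label{extprops}
\begin{enumerate}
\item The extended class commutes with smooth representable pull-backs and with products.
\item If $Z$ is quasi-smooth, then $[Z]^\ext$ is the usual virtual class.
\item The contribution of $\fc_i$ is supported on the closure of $\eta_i$. Its dimension is the virtual dimension at $\eta_i$, which on the chart is $\dim M-\mathrm{rk}\,K$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Smooth pull-backs were treated above. The normal cone of a product is the product of the normal cones, and $\Gr_{Z_1}\times\Gr_{Z_2}$ is closed in $\Gr_{Z_1\times Z_2}$. This proves (1). Part (3) holds because $\dim C_i=\dim M$.

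For (2), let $\mathfrak E$ be the vector bundle stack of the obstruction theory relative to the smooth base. The map $p^*\mathfrak E\to\cU_Z$ is a smooth surjection with irreducible fibers. The preimage of $\fc_i$ is thus integral, and it maps properly and birationally onto the corresponding component of the intrinsic normal cone in $\mathfrak E$. Intersection with the zero section commutes with both operations.
\end{proof}

\begin{Def}
A representable morphism $f:Z'\to Z$ is {\rm equisingular} if the following holds at each closed point of $Z'$. For suitable smooth charts, the completions admit a factorization $\widehat Z'\to\widehat Z\to\widehat Z_0$ in which both $\widehat Z$ and $\widehat Z'$ are formally smooth over $\widehat Z_0$. Here $\widehat Z_0$ is the formal spectrum of a complete noetherian local derived ring.
\end{Def}

\begin{Lemma}\label{equising}
An equisingular morphism $f$ is quasi-smooth, and $f^![Z]^\ext=[Z']^\ext$.
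\end{Lemma}
\begin{proof}
Both completions are obtained from $\widehat Z_0$ by adjoining power series variables. So $\LL_f$ has tor-amplitude in $[-1,0]$.

The definitions of $\Ob$, $\cU$, and $\fc$ make sense over the spectrum of a complete local derived ring, taking for $\cO_M$ a power series ring with its continuous differentials. They commute with completion and with adjoining power series variables, because these are flat maps with geometrically regular fibers. Hence, on both completions, all three objects are pulled back from $\widehat Z_0$. In particular the natural maps
$$f^*\Ob_Z\lra\mathcal Ext^1(f^*\LL_Z,\cO_{Z'^\cl})\longleftarrow\Ob_{Z'}$$
are isomorphisms, and $\cU_{Z'}$ is the pull-back of $\cU_Z$.

Adjoining power series variables to the base ring preserves integrality of schemes of finite type over it. So, after completion, each component $\fc_i$ of $\fc_Z$ is the pull-back of a reduced closed subscheme of $\cU_{\widehat Z_0}$. Since $\widehat Z'$ is flat over $\widehat Z_0$, the derived fiber product $\fc_i\times_ZZ'$ is classical. Therefore $f^![\fc_i]$ is its fundamental class, and summing gives $f^!\fc_Z=\fc_{Z'}$. Finally, $f^!$ commutes with $0^!$ and $p_*$.
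\end{proof}

\subsection{Newton groupoids}\label{newton}
Embed $W$ equivariantly in a representation $V$, with codimension $r$. Choose a finite dimensional representation $F$ and an equivariant map from $F$ onto a generating subspace of the ideal of $W$. Put
$$\Pi=F^{\oplus r}\oplus(V^\vee)^{\oplus n}.$$
A point of $\Pi$ gives a map $\Phi:V\to\CC^{r+n}$ whose first $r$ components $f=(f_1,\dots,f_r)$ vanish on $W$. Let $J$ be its Jacobian matrix and $\delta=\det J$. The function $\delta$ on $V\times\Pi$ is semi-invariant under $\G\times\CC^*$, where $\CC^*$ scales $\Pi$. If $w\in W$ is nonsingular, then $\delta(w,-)$ is a nonzero polynomial on $\Pi$.

To compare different choices we need slightly more generality. Let $B\to\Pi$ be a surjection of representations of the product of $\G$ with a torus. Let $h$ be a nonzero semi-invariant function on $W\times B$ which is divisible by $\delta$. The basic case is $B=\Pi$ and $h=\delta$. The next lemma adapts \cite[\S 5]{Dr}.

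\begin{Lemma}\label{groupoid}
There is an equivariant smooth affine groupoid $R\rightrightarrows W\times B$ over $B$ with the following property. Let $T$ be a $B$-scheme, and let $w\in W(T)$ be such that $h(w)$ is a nonzerodivisor. Then the arrows with source $w$ correspond bijectively to the points $w'\in W(T)$ satisfying
\begin{equation}\label{relation}
\begin{gathered}
w'\equiv w \bmod h(w)^2,\qquad \Phi(w')\equiv\Phi(w)\bmod h(w)^2\delta(w),\\
h(w')\in h(w)\cO_T^\times.
\end{gathered}
\end{equation}
The open set $\{h\neq0\}$ is invariant. On it, there is exactly one arrow between any two points with the same image in $B$.
\end{Lemma}
\begin{proof}
Extend $h$ to a multiple of $\delta$ on $V\times B$. For $v\in\CC^{r+n}$ put $w'=w+h^2J^{\mathrm{adj}}v$, where $h$ and $J$ are evaluated at $w$. By Taylor's formula there are polynomials $q$ and $e$ such that
$$\Phi(w')=\Phi(w)+h^2\delta\,v+h^4q,\qquad h(w')=h\,(1+he).$$
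Define $R'\subset W\times B\times\CC^{r+n}$ by
$$v_i+(h^2/\delta)\,q_i=0\quad(1\le i\le r),\qquad 1+he\neq0.$$

For $T$ and $w$ as in the statement, the points of $R'$ over $w$ are exactly the $w'\in V(T)$ with $f(w')=0$ which satisfy \eqref{relation}. Indeed, if $w'=w+h^2\xi$, the second congruence says that $J\xi=\delta v$ for a unique $v$, that is, $\xi=J^{\mathrm{adj}}v$. The equations of $R'$ are then $f_i(w')/(h^2\delta)=0$.

The projection $R'\to W\times B$ is smooth. Over $\{h=0\}$ this follows from the Jacobian criterion, since $h$ divides $h^2/\delta$, and the fibers there are affine $n$-spaces. Over $\{h\neq0\}$ we may use $w'$ as a coordinate, and $R'$ is the family of varieties $\{f=0,\ h\neq0\}\subset V$. These are nonsingular of dimension $n$, because $\delta$ does not vanish on them. So $W\cap\{h\neq0\}$ is a connected component of each.

Let $R\subset R'$ be the union of the connected components of the fibers which meet the section $v=0$. It is open by \cite[15.6.5]{EGA}. Being smooth over $W\times B$, it is reduced and $\{h\neq0\}$ is dense in it. Hence $w'$ maps $R$ to $W$. By the description of the fibers, $R$ contains every point with $w'\in W$. So $R$ is the closed subscheme $\{w'\in W\}$ of $R'$. It is affine and has the stated universal property.

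Suppose that \eqref{relation} holds and $h=h_1h_2$. The first congruence gives $h_i(w')=e_ih_i(w)$, and the last condition shows that $e_1e_2$ is a unit. Thus
\begin{equation}\label{factor}
h_1(w')\in h_1(w)\cO_T^\times\quad\text{for every factor $h_1$ of $h$.}
\end{equation}
Taking $h_1=\delta$, we see that \eqref{relation} is an equivalence relation. The universal property now gives an inversion on $R$, so the target map is smooth too. Then $h$ is a nonzerodivisor on the schemes of composable arrows. The universal property gives the composition, its axioms, and the equivariance. The last assertion is clear from \eqref{relation}.
\end{proof}

\subsection{The local model and its formal structure}\label{models}
From now on, a {\it family} $(S,\cC,P,Q)$ consists of:
\begin{itemize}
\item a smooth stack $S$ of finite type with affine stabilizers;
\item a family $\cC\to S$ of nodal, possibly disconnected, curves which admits a relatively ample line bundle;
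\item a principal $\G$-bundle $P$ on $\cC$;
\item a quasi-compact open substack $Q\subset\Sec(\cW)$ of sections sending the generic points and nodes to $W^s$.
\end{itemize}
The main example is $Q=\fQ_{g,k,\beta}$, with $S$ open in $\Bun$.

An {\it auxiliary datum} $a$ consists of a choice of $V$ and $F$, a vector bundle $S_a\to S$, a line bundle $A$ on $\cC_a=\cC\times_SS_a$, and a section of $(P\times_\G\Pi)\otimes A$. It gives a map $\cC_a\to[\Pi/(\G\times\CC^*)]$. Along this map we pull back the groupoid of Lemma \ref{groupoid} for $B=\Pi$ and $h=\delta$. We obtain a smooth groupoid on $\cW_a=\cW\times_SS_a$, with quotient stack
$$\cW_a\lra\cY_a\lra\cC_a.$$
The first map is a smooth surjection. The second is flat with affine diagonal, and it is an open immersion on $\{\delta\neq0\}$.

Let $Q_a\subset Q\times_SS_a$ be the open substack where $\delta(u)$ is nonzero at the generic points of the curve. In $\Sec(\cY_a)$, consider the sections which send the generic points to $\{\delta\neq0\}$ and the nodes to nonsingular points. The {\it local model} $Z_a$ is a quasi-compact open substack of such sections which contains the image of $Q_a$. Its choice will not matter.

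These sections have no automorphisms, so $Z_a$ is representable over $S_a$. We have morphisms
$$Q\stackrel{p_a}\longleftarrow Q_a\stackrel{q_a}\lra Z_a,$$
where $p_a$ is smooth and $q_a$ is quasi-smooth by Lemma \ref{smoothsec}.

Pass to a smooth chart of $S_a$, and let $y$ be a closed point of $Z_a$ over it. Let $\widehat Z\to\widehat S$ be the map of completions. Let $\Sigma\subset C$ be the finite set of points which $y$ sends to singular points; these are smooth points of $C$. Let $\widehat Z_\Sigma\to\widehat S$ be the derived formal moduli problem of deformations of the restriction of $y$ to $\coprod_{x\in\Sigma}\Spec\,\widehat\cO_{C,x}$. Let $\widehat Z_0$ be its fiber over the closed point of $\widehat S$.

\begin{Lemma}\label{product}
\begin{enumerate}
\item $\widehat Z_\Sigma$ is the formal spectrum of a complete noetherian local derived ring, and $\widehat Z\to\widehat Z_\Sigma$ is formally smooth.
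\item $\widehat Z_\Sigma\cong\widehat Z_0\times\widehat S$ over $\widehat S$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The cohomology sheaves of $y^*\TT_{\cY_a/\cC_a}$ are supported at the finitely many zeros of $\delta$. The one in degree $-1$ embeds locally in a vector bundle, so it vanishes. Thus the tangent complex of $\widehat Z/\widehat S$ is the direct sum of the stalks, and it has finite dimensional cohomology in degrees $\geq0$.

The tangent complex of $\widehat Z_\Sigma/\widehat S$ is the sum of the stalks at $\Sigma$. The other stalks are concentrated in degree $0$, which gives formal smoothness. Pro-representability is the derived Schlessinger criterion \cite[\S 18.2.5]{Lu}. It applies to any formal moduli problem whose tangent cohomology is finite dimensional in each degree and zero in negative degrees.

For (2), lift the germs of $y$ at $\Sigma$ to arcs in $\cW_a$. Let $\widehat D\to\widehat S$ be the formal moduli problem of these arcs. Choosing formal coordinates on $\cC_a$ and trivializing $P$ near $\Sigma$, we get $\widehat D\cong\widehat D_0\times\widehat S$, where $\widehat D_0$ parametrizes deformations of arcs in $W$.

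The map $\widehat D\to\widehat Z_\Sigma$ is formally smooth, because $\cW_a\to\cY_a$ is smooth. By (1), $\widehat Z_\Sigma$ is the colimit of a sequence of small extensions, so this map has a section. The composite
$$\widehat Z_\Sigma\lra\widehat D\cong\widehat D_0\times\widehat S\lra\widehat Z_0\times\widehat S$$
is a morphism over $\widehat S$ which is the identity on the closed fiber. It induces an isomorphism of tangent complexes, so it is an equivalence.
\end{proof}

\section{The virtual class}

\subsection{Statement of the theorem}
Let $\Gamma$ be the dual graph of a prestable curve, with set of edges $E$. Let $\mathrm{gl}:\fM_\Gamma=\prod_v\fM_{g_v,k_v}\to\fM_{g,k}$ be the gluing map of the stacks of prestable curves, and let $\Delta:X^E\to X^{2E}$ be the diagonal. Since base points avoid nodes,
\begin{equation}\label{cut}
\fQ_{g,k,\beta}\times_{\fM_{g,k}}\fM_\Gamma=\coprod_{\sum\beta_v=\beta}\Big(\prod_v\fQ_{g_v,k_v,\beta_v}\Big)\times_{X^{2E}}X^E
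\end{equation}
as derived stacks.

\begin{Thm}\label{main}
Let $(W,\G,\theta)$ satisfy $(i)$--$(iii)$ of \S\ref{setup}. There are canonical classes $[\fQ_{g,k,\beta}]^\vir\in A_*(\fQ_{g,k,\beta})$, symmetric in the markings, with the following properties.
\begin{enumerate}
\item On the open substack of quasimaps with values in the lci locus of $W$, the class is the one defined by the perfect obstruction theory \eqref{obs}.
\item On the stack \eqref{cut},
$$\mathrm{gl}^![\fQ_{g,k,\beta}]^\vir=\sum_{\sum\beta_v=\beta}\Delta^!\prod_v[\fQ_{g_v,k_v,\beta_v}]^\vir.$$
\item If $W$ is normal and $\QQ$-Gorenstein, with canonical class $K_W\in\Pic^\G(W)\otimes\QQ$, then the class has pure dimension
$$(1-g)(\dim X-3)+k-\beta(K_W).$$
\end{enumerate}
\end{Thm}

By restriction, every $Q^\epsilon_{g,k,\beta}$ acquires a virtual class. By (1), it is the class of \cite{CKM} if $W$ is lci. For every $W$ it is the Gromov--Witten class when $\epsilon$ is large. The proof occupies the rest of this section.

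\subsection{Construction}

\begin{Prop}\label{construction}
For every family $(S,\cC,P,Q)$ there is a unique class $[Q]^\vir\in A_*(Q)$ such that
\begin{equation}\label{defining}
p_a^*[Q]^\vir=q_a^![Z_a]^\ext
\end{equation}
for every auxiliary datum $a$.
\end{Prop}

\begin{proof}
{\it Step 1: any two data $a,b$ give the same class on $Q_{ab}=Q_a\times_QQ_b$.} Apply Lemma \ref{groupoid} with $B=\Pi_a\times\Pi_b$, $\Phi=\Phi_a$, and $h=(\delta_a\delta_b)^2$. The congruence $w'\equiv w\bmod h^2$ does not depend on the embedding of $W$. Together with \eqref{factor}, it implies the relations \eqref{relation} for both $a$ and $b$. So this groupoid maps to the other two.

Over $S_{ab}=S_a\times_SS_b$ we obtain a quotient $\cY_{ab}$ of $\cW$, with maps to the pull-backs of $\cY_a$ and $\cY_b$. These maps are smooth, since $\cW$ is a smooth cover of all three stacks. Define $q_{ab}:Q_{ab}\to Z_{ab}$ as before, with $Z_{ab}$ small enough to map to $Z_a$ and $Z_b$. By Lemma \ref{smoothsec}, both of these maps are smooth. By Lemma \ref{extprops}(1) and functoriality, $q_a^![Z_a]^\ext$ and $q_b^![Z_b]^\ext$ both pull back to $q_{ab}^![Z_{ab}]^\ext$.

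{\it Step 2: for each $m$ there is a datum $b$ such that the complement of $Q_b$ has codimension $\geq m$ in every fiber of $Q\times_SS_b\to Q$.} We call such a datum {\it $m$-generic}. Let $A$ be a high power of a relatively ample line bundle. Let $S_b$ be the vector bundle $\pi_*((P\times_\G\Pi)\otimes A)$, with its tautological section. We take $A$ so positive that sections can be prescribed at any $m$ smooth points on a component of any fiber.

Given $u$ and a component, choose $m$ such points $x_i$ which are not base points. If $\delta(u)$ vanishes on the component, then the value of the section at each $x_i$ is a zero of the nonzero polynomial $\delta(u(x_i),-)$. These are $m$ independent conditions.

{\it Step 3: descent.} Let $b$ be $m$-generic, and let $Q'\to Q$ be representable and of finite type. By homotopy invariance and excision, pull-back to $Q'\times_QQ_b$ is an isomorphism on $A_j(Q')$ for $j>\dim Q'-m$. Taking $Q'=Q$, equation \eqref{defining} for $b$ defines the components of $[Q]^\vir$ in this range. By Step 1 and the case $Q'=Q_a$, they satisfy \eqref{defining} for every $a$. In particular they do not depend on $b$. Letting $m$ grow defines all components.

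It remains to see that only finitely many are nonzero. Fix a $1$-generic $a$, so that $Q_{ab}\to Q_b$ is surjective for all $b$. A component of $\fc_{Z_b}$ contributes only if its support meets the image of $Q_b$. In that case its pull-back to $Z_{ab}$ is nonzero, and it consists of components of the pull-back of $\fc_{Z_a}$. So the only dimensions that occur are the finitely many coming from $Z_a$.
\end{proof}

\subsection{The lci locus and the dimension}\label{dimension}
The construction commutes with restriction to open substacks of $Q$. If all sections in $Q$ take values in the lci locus, we may choose $Z_a$ quasi-smooth, by Lemma \ref{lci}. Then $[Z_a]^\ext$ is the virtual pull-back of $[S_a]$, by Lemma \ref{extprops}(2). By functoriality, so is $q_a^![Z_a]^\ext$. This proves Theorem \ref{main}(1).

Now let $W$ be normal and $\QQ$-Gorenstein. Canonical sheaves are compatible with smooth morphisms, so $\cY_a$ has a relative canonical $\QQ$-line bundle $K_\cY$. Its pull-back to $\cW_a$ is $K_W\otimes\det T_{\cW_a/\cY_a}$. The function
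\begin{equation}\label{kappa}
\kappa(y)=-\deg y^*K_\cY
\end{equation}
is locally constant on $Z_a$.

On the lci locus, $\TT_{\cY_a/\cC_a}$ is perfect of rank zero, so $\kappa$ is the virtual dimension of $Z_a$ over $S_a$. By Lemma \ref{lci}, all the points $\eta_i$ of \S\ref{extended} lie in this locus. By Lemma \ref{extprops}(3), $[Z_a]^\ext$ has dimension $\dim S_a+\kappa$. The virtual relative dimension of $q_a$ is
$$\chi(C,u^*T_{\cW_a/\cY_a})=n(1-g)-\beta(K_W)-\kappa.$$
Since $\dim\Bun=3g-3+k+(g-1)\dim\G$, this proves Theorem \ref{main}(3).

\subsection{The splitting axiom}

\begin{Lemma}\label{functorial}
The classes of Proposition \ref{construction} have the following properties.
\begin{enumerate}
\item They commute with pull-back along a representable morphism $S'\to S$ of smooth stacks.
\item For a disjoint union of two families of curves over $S_1\times S_2$, we have $[Q_1\times Q_2]^\vir=[Q_1]^\vir\times[Q_2]^\vir$.
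\item Suppose that $\cC$ is obtained from $\widetilde\cC\to S$ by gluing pairs of sections. Let $f:Q\to\widetilde Q$ be the map given by pull-back to $\widetilde\cC$. Then $f$ is quasi-smooth and $f^![\widetilde Q]^\vir=[Q]^\vir$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Step 3 above, it suffices to check each identity after pull-back by $m$-generic data, for all $m$. Such data remain $m$-generic under base change, products, and pull-back to $\widetilde\cC$.

In (1), the local model over $S'$ is $Z_a\times_SS'$. By Lemma \ref{product}, the completions of this stack and of $Z_a$ are both formally smooth over $\widehat Z_0$. So the map between them is equisingular, and Lemma \ref{equising} applies.

In (2), the local model is the product of the two local models, and we use Lemma \ref{extprops}(1).

In (3), $f$ is a base change of the diagonal of a smooth $S$-stack, so it is quasi-smooth. Consider the map $Z_a\to\widetilde Z_a$ of local models. The set $\Sigma$ contains no node, so both completions are formally smooth over the same $\widehat Z_\Sigma$. This map is therefore equisingular. The composites $Q_a\to Z_a\to\widetilde Z_a$ and $Q_a\to\widetilde Q_a\to\widetilde Z_a$ agree, and we conclude by Lemma \ref{equising} and functoriality.
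\end{proof}

We can now prove Theorem \ref{main}(2). Let $Q'$ be the stack \eqref{cut}, viewed as a family over $S'=S\times_{\fM_{g,k}}\fM_\Gamma$. By part (1) of the lemma, $\mathrm{gl}^![\fQ_{g,k,\beta}]^\vir=[Q']^\vir$.

Let $\widetilde Q$ be the disjoint union of the stacks $\prod_v\fQ_{g_v,k_v,\beta_v}$. It is a family over an open substack $\widetilde S$ of a product of stacks of bundles, and by part (2) its virtual class is the product class. The map $S'\to\widetilde S$ forgets the gluing of the bundles at the nodes, and it is representable. By parts (3) and (1), both maps in
$$Q'\lra\widetilde Q\times_{\widetilde S}S'\lra\widetilde Q$$
preserve virtual classes under pull-back. Their composite is the derived base change of $\Delta$. Hence $[Q']^\vir=\Delta^![\widetilde Q]^\vir$.

Symmetry in the markings follows from the uniqueness in Proposition \ref{construction}. Theorem \ref{main} is proved.

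\section{Quasimap invariants and wall-crossing}

In this section $X$ is projective.

\subsection{Invariants and the $I$-function}
We have the usual evaluation maps $ev_i$ and cotangent classes $\psi_i$. For $a_1,\dots,a_k\in H^*(X,\QQ)[\psi]$, put
$$\langle a_1,\dots,a_k\rangle^\epsilon_{g,k,\beta}=\int_{[Q^\epsilon_{g,k,\beta}]^\vir}\prod_{i=1}^k ev_i^*a_i(\psi_i).$$
A quasimap is $\epsilon$-stable if and only if the pieces obtained by cutting nodes are. So Theorem \ref{main}(2) gives, as in \cite{Be}, the splitting axioms of a Cohomological Field Theory on $H^*(X,\QQ)$ over the Novikov ring. As in the lci case, no unit axiom is claimed.

Generators of $\Gamma(W,L_\theta)^\G$ give a map $[W/\G]\to[\CC^{N+1}/\CC^*]$ which embeds $X$ in $\PP^N$. We may assume $N\geq1$. Let $H$ be the hyperplane class. Composition gives a morphism
$$j:\fQ_{g,k,\beta}\lra\fQ_{g,k,d(\beta)}(\PP^N)$$
which preserves the curve, the bundle $\cL$, and the lengths of base points.

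\begin{Lemma}
The morphism $j$ is representable and proper.
\end{Lemma}
\begin{proof}
It is representable because $\G$ acts freely on $W^s$. Consider a family of prestable quasimaps to $\PP^N$ over a pointed nonsingular curve, lifted to $[W/\G]$ away from the central fiber. Off its base locus the family maps to $X$. So the lift extends uniquely to the complement of the base points of the central fiber. These are finitely many nonsingular points of the total space. The principal bundle extends across them by \cite[Lemma 4.3.2]{CKM}. The section extends, and both extensions are unique, by Hartogs' theorem.
\end{proof}

Let $\fT_d$ be the stack of prestable quasimaps to $\PP^N$ of degree $d>0$ from a nonsingular one-pointed rational curve. Let $w$ be its cotangent class. Put the marking at $\infty\in\PP^1$ and expand the $N+1$ sections there. This presents $\fT_d$ as the quotient of a vector bundle $\VV\to\PP^N$ by the group of affine transformations of the line. The $\CC^*$-equivariant Euler class of $\VV$ is $\prod_{i=1}^d(H+iw)^{N+1}$. Since $[\VV/\CC^*]\to\fT_d$ is an affine line bundle,
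\begin{equation}\label{poly}
A_*(Y\times_{\PP^N}\fT_d)=A_*(Y)[w]
\end{equation}
for every quotient stack $Y$ over $\PP^N$.

Let $\fT_\beta\subset\fQ_{0,1,\beta}$ be the open substack where the curve is nonsingular. By \eqref{poly}, the push-forward of $[\fT_\beta]^\vir$ to $X\times_{\PP^N}\fT_{d(\beta)}$ is a polynomial $\tau_\beta(w)\in A^*(X)[w]$.

\begin{Def}
For $\beta\neq0$ put
$$I_\beta(z)=\frac{\tau_\beta(z)}{\prod_{i=1}^{d(\beta)}(H+iz)^{N+1}}\in A^*(X)[z,z^{-1}],\qquad \mu_\beta(z)=[zI_\beta(z)]_+,$$
where $[\ ]_+$ keeps the nonnegative powers of $z$.
\end{Def}

The space $\fT_\beta\times_{\fT_{d(\beta)}}\VV$ parametrizes quasimaps from a parametrized $\PP^1$ with no base point at $\infty$. By construction, $I_\beta$ is the push-forward of its equivariant virtual class under $ev_\infty$, defined by localization. So $I_\beta$ does not depend on the embedding of $X$. If $W$ is lci, virtual localization \cite{GP} identifies it with the coefficient $ev_*([F_0]^\vir/e^{\CC^*}(N^\vir_{F_0}))$ of the $I$-function in \cite[\S 7.3]{CKM}.

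Fix a wall $1/d_0$. The superscript $-$ will refer to $\epsilon=1/d_0$, and the superscript $+$ to a slightly larger $\epsilon$. By a {\it tail} we mean a nonsingular rational component of degree $d_0$ with one node and no marking. For quasimaps to $\PP^N$ there are two standard morphisms, see \cite[\S 3.2]{CK2} and \cite[\S 3.2]{St}. The morphism $c$ replaces each tail by a base point of length $d_0$. The morphism $b_l$ does the same with each of the last $l$ markings.

\begin{Thm}\label{wall}
If $2g-2+k+d(\beta)/d_0>0$, then
$$c_*j_*[Q^+_{g,k,\beta}]^\vir=\sum\frac{(-1)^l}{l!}\,b_{l*}j_*\Big(\prod_{i=1}^l ev_{k+i}^*\mu_{\beta_i}(-\psi_{k+i})\cap[Q^-_{g,k+l,\beta_0}]^\vir\Big)$$
in the Chow group of $Q^-_{g,k,d(\beta)}(\PP^N)\times_{(\PP^N)^k}X^k$. The sum is over $l\geq0$ and all decompositions $\beta=\beta_0+\beta_1+\dots+\beta_l$ with $d(\beta_i)=d_0$ for $i\geq1$.
\end{Thm}

For lci $W$ this is the formula of \cite{Zhou}, solved for the other chamber.

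\subsection{An identity for projective space}
Assume that $2g-2+k+d/d_0>0$. Let $\fP_{k,d}$ be the stack of prestable quasimaps to $\PP^N$ of genus $g$ and degree $d$ which satisfy the ampleness condition for $+$ and the length condition for $-$. It contains the two moduli stacks as open substacks: $\fP^-_{k,d}$, where there is no tail, and $\fP^+_{k,d}$, where there is no base point of length $d_0$. The morphism $c:\fP_{k,d}\to\fP^-_{k,d}$ is a retraction. We may require some of the original markings to map into $X$. This closed condition plays no role below, and we suppress it.

Put $\fT=\fT_{d_0}$. Let $\fT^0\subset\fT$ be the reduced closed substack of quasimaps with a base point of length $d_0$, and let $\fT^+$ be its complement. Using translations to remove one coefficient of weight one, we see that $ev:\fT^+\to\PP^N$ is a bundle of weighted projective stacks. The fibers have dimension $(N+1)d_0-2$, and the product of their weights is $(d_0!)^{N+1}$. Put
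$$s_m=ev_*(w^m\cap[\fT^+]),\qquad \sigma(z)=\sum_{m\geq0}s_mz^{-m-1},$$
and
$$E(w)=\frac1w\prod_{i=1}^{d_0}(H+iw)^{N+1}.$$
The last expression is a polynomial, since $H^{N+1}=0$.

\begin{Lemma}\label{segre}
We have $[\fT^0]=E(w)$ and $E(z)\sigma(z)=1$.
\end{Lemma}
\begin{proof}
The preimage of $\fT^0$ in $\VV$ consists of the polynomials $x\cdot(t+a)^{d_0}$ with $x\in\PP^N$ and $a\in\CC$. It is nonsingular and contains the zero section, and the direction $a$ has weight $w$. This gives the first formula.

Hence $E(w)$ vanishes on $\fT^+$, and
$$E(z)\sigma(z)=ev_*\frac{E(z)-E(w)}{z-w}.$$
The integrand is homogeneous of degree equal to the fiber dimension. So only its pure power of $w$ contributes. That term has coefficient $(d_0!)^{N+1}$, and its integral is $1$.
\end{proof}

Attaching $l$ ordered tails defines a morphism
$$\iota_l:\fP_{k+l,d-ld_0}\times_{(\PP^N)^l}\fT^l\lra\fP_{k,d}.$$
In $\fP_{k,d}$, an unmarked rational tree of degree $d_0$ is irreducible. So the source of $\iota_l$ is open and closed in the base change of the gluing map $\fM_{g,k+l}\times\fM_{0,1}^l\to\fM_{g,k}$. That map is finite and unramified, and its normal bundle has Chern roots $\nu_i=-\psi_{k+i}-w_i$. For $\alpha\in A_*(\fP_{k,d})$, let
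$$\alpha_l\in A_*(\fP^-_{k+l,d-ld_0})[w_1,\dots,w_l]$$
be the restriction of $\iota_l^!\alpha$ to the open substack with no further tails.

Let $\rho$ be the linear map which, in each monomial in $w_1,\dots,w_l$ and for every $i$, makes the substitution
$$w_i^m\longmapsto -ev_{k+i}^*[z^m\sigma(z)]_+\big|_{z=-\psi_{k+i}}\qquad(m\geq0).$$
We have $[z^{m+1}\sigma]_+=z[z^m\sigma]_++s_m$. This and Lemma \ref{segre} show that, in the $i$-th variable,
\begin{equation}\label{rho}
\nu_iw_i^m\longmapsto ev_{k+i}^*s_m,\qquad E(w_i)\longmapsto-1.
\end{equation}

\begin{Prop}\label{identity}
For every $\alpha\in A_*(\fP_{k,d})$,
$$c_*\big(\alpha|_{\fP^+_{k,d}}\big)=\sum_{l\geq0}\frac1{l!}\,b_{l*}\rho(\alpha_l).$$
\end{Prop}
\begin{proof}
We use induction on $d$. The finite morphism $\iota_1$ is surjective onto the complement of $\fP^-_{k,d}$. By excision and \eqref{poly}, it is enough to treat two kinds of classes.

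{\it Case 1: $\alpha=\iota_{1*}(w^m\gamma)$, with $\gamma\in A_*(\fP_{k+1,d-d_0})$.} The preimage of $\fP^+_{k,d}$ under $\iota_1$ is $\fP^+_{k+1,d-d_0}\times_{\PP^N}\fT^+$. So the left side is
$$b_{1*}\big(ev_{k+1}^*s_m\cap c_*(\gamma|_{\fP^+})\big).$$

On the right side, $\alpha_0=0$. Over the locus with exactly $l$ ordered tails, the base change of $\iota_1$ is a disjoint union of $l$ sections. The excess intersection formula gives
$$\alpha_l=\sum_{i=1}^l\nu_iw_i^m\gamma_{l-1}^{(i)},$$
where $\gamma^{(i)}_{l-1}$ is $\gamma_{l-1}$ with its marking $k+1$ relabeled $k+i$. By \eqref{rho} and the symmetry of $b_l$, the right side is
$$b_{1*}\Big(ev_{k+1}^*s_m\cap\sum_{l\geq1}\frac1{(l-1)!}\,b_{l-1*}\rho(\gamma_{l-1})\Big).$$
The two sides agree by the induction hypothesis for $\gamma$.

{\it Case 2: $\alpha=[\overline D]$, the closure of an integral closed substack $D\subset\fP^-_{k,d}$.} Since $c(\overline D)=D$, all terms are classes of dimension $\dim D$ supported on $D$. They are thus multiples of $[D]$. We may compute the multiples after replacing $D$ by a nonsingular variety, \'etale over a dense open substack. So we assume that the base points of length $d_0$ over $D$ are given by $r$ disjoint sections $x_1,\dots,x_r$. If $r=0$, then $c^{-1}(D)=D$ and both sides equal $[D]$.

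Let $r>0$. Remove these base points, and blow up the family of curves over $D\times\mathbb A^r$ along the loci $x_i\times\{t_i=0\}$. Then reinsert the base points along the strict transforms of the $x_i$. This identifies $D\times[\mathbb A^1/\CC^*]^r$ with the reduced closed substack of $c^{-1}(D)$ where there are still $r$ base points of length $d_0$. The inverse is given by $c$ and the smoothing parameters $t_i$ of the new nodes. This substack is irreducible and contains $D$ as an open substack, so it is $\overline D$.

It does not meet $\fP^+_{k,d}$, so the left side is zero. It is transverse to the gluing maps, and its tails lie in $\fT^0$. Hence $\alpha_l$ is the sum, over the ordered $l$-tuples of distinct sections $x_i$, of $\prod_{i=1}^lE(w_i)$ times the class of the corresponding copy of $D$. By \eqref{rho}, the right side is $\sum_l(-1)^l\binom rl[D]=0$.
\end{proof}

\subsection{Proof of the wall-crossing formula, and consequences}
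Let $\alpha$ be the push-forward of the virtual class of $j^{-1}(\fP_{k,d(\beta)})\subset\fQ_{g,k,\beta}$. Its restriction to $\fP^+$ is $j_*[Q^+_{g,k,\beta}]^\vir$. Gysin maps commute with proper push-forward, so Theorem \ref{main}(2) gives
$$\alpha_l=\sum_{\beta_0+\dots+\beta_l=\beta}j_*\Big(\prod_{i=1}^lev_{k+i}^*\tau_{\beta_i}(w_i)\cap[Q^-_{g,k+l,\beta_0}]^\vir\Big),$$
where $d(\beta_i)=d_0$ for $i\geq1$. By Lemma \ref{segre}, $\tau_{\beta_i}(z)\sigma(z)=zI_{\beta_i}(z)$. So $\rho$ replaces $\tau_{\beta_i}(w_i)$ by $-\mu_{\beta_i}(-\psi_{k+i})$, and Proposition \ref{identity} becomes Theorem \ref{wall}.\qed

\begin{Cor}\label{numerical}
If $2g-2+k>0$, then for every $\epsilon>0$,
$$\langle a_1,\dots,a_k\rangle^\epsilon_{g,k,\beta}=\sum\frac1{l!}\langle a_1,\dots,a_k,\mu_{\beta_1}(-\psi),\dots,\mu_{\beta_l}(-\psi)\rangle^{GW}_{g,k+l,\beta_0}.$$
The sum is over $l\geq0$ and $\beta=\beta_0+\dots+\beta_l$ with $0<d(\beta_i)\le1/\epsilon$ for $i\geq1$.
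\end{Cor}
\begin{proof}
The morphisms $j$, $c$, and $b_l$ preserve the evaluation maps and cotangent lines at the markings they keep. Consider the series
$$\sum_{l,\beta}\frac{q^\beta}{l!}\langle a_1,\dots,a_k,{\bf t},\dots,{\bf t}\rangle_{g,k+l,\beta}.$$
By Theorem \ref{wall}, its $+$ version is obtained from its $-$ version by the translation ${\bf t}\mapsto{\bf t}-\sum_{d(\beta)=d_0}q^\beta\mu_\beta(-\psi)$. Invert these translations and compose them for all $d_0\le1/\epsilon$. For $d_0=1$ the $+$ side is Gromov--Witten theory, by Theorem \ref{main}(1).
\end{proof}

\begin{EG}
Let $W$ be normal and $\QQ$-Gorenstein. By Theorem \ref{main}(3), $\mu_\beta(z)$ is homogeneous of degree $1+\beta(K_W)$, so it vanishes if $\beta(K_W)<-1$.

Now let $X$ be any Fano manifold with $-K_X=rH$ and $r\geq2$, and let $W=\Spec\oplus_mH^0(X,mH)$. Then $\mu_\beta=0$ for all $\beta$. So for $2g-2+k>0$ and every $\epsilon$, the quasimap invariants equal the Gromov--Witten invariants of $X$.
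\end{EG}

\section{Deformation invariance}

A {\it family of targets} is a flat affine morphism $W_T\to T$ of finite type, over a nonsingular affine curve, with a fiberwise $\G$-action. We require every fiber $W_t$ to be a variety satisfying $(i)$--$(iii)$ of \S\ref{setup} for a fixed $\theta$. In this section we fix only the degree $\beta$ of the principal bundle, and sum over the finitely many classes inducing it.

The quasimap stacks of $W_T$ map to $T$, and their fibers are those of the $W_t$. We call a collection of classes on the fibers {\it deformation invariant} if they are the Gysin restrictions of one class on the total space.

\subsection{Terminal singularities}

\begin{Thm}\label{terminal}
Assume that every $W_t$ has terminal singularities and that $K_{W_T/T}$ is $\QQ$-Cartier. Then the classes $[\fQ_{g,k,\beta}(W_t)]^\vir$ are deformation invariant.
\end{Thm}
\begin{proof}
Embed $W_T$ in $V\times T$. The proof of Lemma \ref{groupoid} uses only that $W\times B$ is integral and that its fibers over $B$ are geometrically integral of dimension $n$. So it applies to $W_T\times\Pi\to T\times\Pi$. We obtain a local model $Z\to S_a\times T$ and a quasi-smooth morphism $q_a:Q_a\to Z$. Over each $t$ they restrict to those for $W_t$.

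The function $\kappa$ of \eqref{kappa} is locally constant on $Z$. Let $Z^\circ$ be the open substack of sections which meet only nonsingular points. By Lemma \ref{smoothsec}, it is smooth over $S_a\times T$ of relative dimension $\kappa$.

{\it Claim: the fibers of $Z\setminus Z^\circ\to S_a\times T$ have dimension $<\kappa$.}

Fix $t$, and let $\widetilde W\to W_t$ be the functorial resolution \cite[Theorem 3.36]{Ko}. It is an isomorphism over the nonsingular locus, and the preimage of the singular locus is a divisor. Since $W_t$ is terminal, $K_{\widetilde W/W_t}$ is effective and is supported on the whole of this divisor. The resolution commutes with smooth morphisms. It therefore descends along the Newton groupoid to a projective morphism $\widetilde\cY\to\cY_a$, with $\widetilde\cY$ smooth over $\cC_a$.

A section $y$, defined over any field, meets the singular locus only at finitely many smooth points of the curve. So it lifts uniquely to a section $\widetilde y$ of $\widetilde\cY$. By Lemma \ref{smoothsec}, $\Sec(\widetilde\cY)$ is smooth over $S_a$ at $\widetilde y$, of relative dimension
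$$-\deg\widetilde y^*K_{\widetilde\cY}=\kappa(y)-\deg\widetilde y^*K_{\widetilde\cY/\cY_a}.$$
This is less than $\kappa(y)$ if $y\notin Z^\circ$. Applying this to the generic points of a fiber of $Z\setminus Z^\circ$ proves the claim.

By the claim, restriction from $Z_t$ to $Z_t^\circ$ is injective on classes of dimension $\dim S_a+\kappa$. By \S\ref{dimension}, $[Z_t]^\ext$ has this dimension. So does the Gysin restriction of $[\overline{Z^\circ}]$ to $Z_t$. Both restrict to $[Z_t^\circ]$, so they are equal.

Now take $a$ to be $m$-generic with $m$ large. Then $q_a^![\overline{Z^\circ}]$ is the pull-back of a class on $\fQ_{g,k,\beta}(W_T)$. Since $q_a^!$ commutes with Gysin maps, this class restricts to $[\fQ_{g,k,\beta}(W_t)]^\vir$ for every $t$.
\end{proof}

\subsection{Canonical singularities}

\begin{Thm}\label{nogo}
For $\G=(\CC^*)^2$ there are two Gorenstein families of targets $W'$ and $W''$ over $\mathbb A^1$, and a degree $\beta$, with the following properties.
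\begin{enumerate}
\item $W'_0=W''_0$ is a threefold with an isolated canonical singularity, and all other fibers are nonsingular.
\item For small $\epsilon$, the stacks $Q^\epsilon_{0,2,\beta}$ of both families are proper over $\mathbb A^1$.
\item For $t\neq0$, the virtual class of $Q^\epsilon_{0,2,\beta}(W'_t)$ has degree $0$, and that of $Q^\epsilon_{0,2,\beta}(W''_t)$ has degree $-1$.
\end{enumerate}
Consequently, no extension of the virtual classes of \cite{CKM} to Gorenstein canonical singularities is deformation invariant.
\end{Thm}
\begin{proof}
Let $\chi_1,\chi_2$ be a basis of characters of $\G$, and put $\chi_3=-\chi_1-\chi_2$. On $\CC^7$ take coordinates $x_i$ of weight $\chi_i$, $y_i$ of weight $-\chi_i$, and $v$ of weight zero. Put $v_i=v+it$ for $i=1,2,3$. With $\{i,j,k\}=\{1,2,3\}$, define
\begin{align*}
W'_t&: & x_iy_i&=v_jv_k, & x_ix_j&=v_ky_k, & y_iy_j&=v_kx_k;\\
W''_t&: & x_iy_i&=v(v+t), & x_ix_j&=(v+t)y_k, & y_iy_j&=vx_k.
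\end{align*}

The first equations are the $2\times2$ minors of a $3\times3$ matrix with diagonal $(v_1,v_2,v_3)$. So $W'\subset\CC^8$ is the cone over the nonsingular hyperplane section $v_1-2v_2+v_3=0$ of $\PP^2\times\PP^2$. The second equations define the cone over the Segre embedding of $(\PP^1)^3$. Both families are thus flat and Gorenstein. Their fibers over $t\neq0$ are affine open subsets of these nonsingular threefolds. Their common fiber over $0$ is the anticanonical cone over the del Pezzo surface of degree six. This gives (1).

Take $\theta=\chi_1-\chi_3$. By the equations, both coordinate rings are spanned over $\CC[v,t]$ by the monomials $x_i^ay_j^b$ with $i\neq j$. There is exactly one such monomial of each weight. So the invariant ring is $\CC[v,t]$, and the semistable locus is $\{x_1y_3\neq0\}$. On this locus the remaining coordinates are determined by $x_1,y_3,v,t$. In every fiber it is therefore $\G\times\mathbb A^1$, and $(i)$--$(iii)$ hold.

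Let $\beta(\chi_1)=\beta(\chi_2)=1$, so that $\beta(\chi_3)=-2$. Along a quasimap, the invariant $x_iy_i$ is constant. It must vanish, because $\beta(\chi_i)\neq0$. For $W'$ this forces $v=t=0$, and for $W''$ it forces $v(v+t)=0$. By Theorem \ref{CKMthm} the moduli stacks are proper over $\Spec\,\CC[v,t]$, so (2) follows. Moreover $Q^\epsilon_{0,2,\beta}(W'_t)$ is empty for $t\neq0$.

Consider $W''_t$ with $t\neq0$. If $v\neq0$, the equation $y_2y_3=vx_1$ shows that $y_2$ is nonzero on every component of the curve. This is impossible for a section of a line bundle of degree $-1$. So $v=0$, and all quasimaps lie in the open set $\{v+t\neq0\}$. The functions $\xi_i=x_i/(v+t)$ identify this set with $\{\xi_1\xi_2\xi_3\neq1\}\subset\CC^3$, and its stable locus with $\{\xi_1\xi_2\neq0\}$.

The sections $\xi_1,\xi_2$ are determined by their single zeros $q_1,q_2$, and $\xi_3\in H^0(\cO(-q_1-q_2))=0$. The moduli stack therefore parametrizes two-pointed chains of rational curves with two further points $q_1,q_2$, which may coincide, such that each component contains one of them. It is $\PP^1$, with coordinate $q_1/q_2$.

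The sections $\xi_1$ and $\xi_2$ are unobstructed, so the obstruction bundle is $R^1\pi_*\cO(-q_1-q_2)$. Since $R^\bullet\pi_*\cO(-q_2)=0$, it is isomorphic to
$$\cO(-q_2)|_{q_1}=\cO_{\PP^1}(-\{q_1=q_2\}),$$
which has degree $-1$. This proves (3).

In a proper family, the Gysin restrictions of a class have constant degree. A deformation invariant class for the common central fiber would thus have degree both $0$ and $-1$.
\end{proof}

\begin{Rmk}
In this example the moduli stacks are proper, but the quotient $X$ is the affine line. We do not know an example with $X$ projective. We also do not claim that the properties in Theorem \ref{main} characterize the virtual classes, and we have not treated orbifold quotients.
\end{Rmk}

\end{document}
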